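\documentclass[11pt,reqno]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,titlesec}
\usepackage[colorlinks]{hyperref}
\titleformat{\subsection}[runin]{\normalfont\bfseries}{\thesubsection.}{.5em}{}[.]
\titleformat{\subsubsection}[runin]{\normalfont\bfseries}{\thesubsubsection.}{.3em}{}[.]
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\FF}{\mathbf F}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cC}{\mathcal C}
\newcommand{\cS}{\mathcal S}
\newcommand{\cK}{\mathcal K}
\newcommand{\sU}{\mathsf U}
\newcommand{\T}{^{\mathsf T}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
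\newcommand{\smin}{s_{\min}}
\DeclareMathOperator{\codim}{codim}

\title{\bf\Large The Brown measure law for polynomials\\ in random permutation matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Evaluate a noncommutative polynomial with matrix coefficients at independent uniform permutation matrices and their inverses. We show that the empirical eigenvalue distribution converges weakly in probability to the Brown measure of the same polynomial in free Haar unitaries. No hypothesis on the polynomial is needed. The sum of the generators corresponds to the oriented Kesten--McKay law, recently proved by He and Huang. Our main estimate is a polynomial lower bound on the least singular value at almost every shift. For random regular digraphs of fixed degree we prove this bound at every shift with at most two exceptions, and deduce the oriented Kesten--McKay law on mesoscopic scales.
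\end{abstract}

\section{Introduction and main results}

This paper concerns the eigenvalues of non-Hermitian matrices built from random permutations. Let $\FF$ be the free group on $g_1,\dots,g_d$, and let $p=\sum_{g\in\FF}p_g\otimes g$ be a finite sum with coefficients $p_g\in\C^{k\times k}$. Substituting independent uniform $N\times N$ permutation matrices $P_1,\dots,P_d$ for the generators gives a $kN\times kN$ matrix $p_N$. We write $\mu_B$ for the empirical eigenvalue measure of a matrix $B$.

The candidate for the limit of $\mu_{p_N}$ is the Brown measure \cite{Brown}. Let $\nu_z$ be the spectral distribution of $|p-z|$ on $\C^k\otimes\ell^2(\FF)$ with respect to the normalized trace, and put
\[
 U_p(z)=\int\log s\dd\nu_z(s)\,,\qquad \mu_p=\frac1{2\pi}\Delta U_p\,.
\]
For self-adjoint $p$, convergence to $\mu_p$ follows from asymptotic freeness \cite{Nica}. For $p=g_1+\dots+g_d$ with $d\geq2$, the Brown measure is the oriented Kesten--McKay law \cite{HL}
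\[
 \mu_d(\mathrm d^2z)=\frac{d^2(d-1)}{\pi(d^2-|z|^2)^2}\mathbf 1_{\{|z|<\sqrt d\}}\dd^2z\,.
\]
He and Huang \cite{HH} proved that $\mu_d$ is the limiting eigenvalue distribution of a uniform $d$-regular digraph, as conjectured in \cite{BCh,Cook}. For Gaussian and Wigner matrices, Belinschi, \'Sniady and Speicher \cite{BSS} conjectured that every polynomial obeys its Brown measure. We prove the analogue of this conjecture for permutations.

\begin{theorem}\label{thm:brown}
For all fixed $d,k\geq1$ and every $p$, the measure $\mu_{p_N}$ converges weakly in probability to $\mu_p$ as $N\to\infty$.
\end{theorem}

This covers weighted sums, commutators, and random lifts of any finite directed or undirected graph with arbitrary complex weights, together with their non-backtracking matrices.

By Girko's Hermitization \cite{Girko}, the difficulty is to bound the least singular value $\smin(p_N-z)$ from below. Let $A$ be the adjacency matrix of a uniform $d$-regular digraph on $N$ vertices without loops or multiple edges. The polynomial bound for $\smin(A-w)$ in \cite{LLTTY} has a failure probability that is small only for large $d$. For fixed $d$, the estimate of \cite[Theorem~1.3]{HH} is
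\begin{equation}\label{eq:HH}
 \Pp\bigl(\smin(A-w)\leq e^{-cN}\bigr)=o(1)\,,\qquad c>0\,,\quad w\in\mathbb Q(i)\setminus\{0,d\}\,.
\end{equation}
Its proof is arithmetic. We use no arithmetic, and obtain polynomial bounds.

\begin{theorem}\label{thm:small}
For every $p$ and Lebesgue almost every $z\in\C$, there is $K=K(p,z)$ such that $\Pp(\smin(p_N-z)\leq N^{-K})=o(1)$.
\end{theorem}

For digraphs the exceptional shifts can be listed.

\begin{theorem}\label{thm:digraph}
Fix $d\geq2$ and $w\in\C\setminus\{d\}$, with $w\neq0$ if $d=2$. There is $K=K(d,w)$ such that, for every deterministic sequence $w_N\to w$,
\[
 \Pp\bigl(\smin(A-w_N)\leq N^{-K}\bigr)=o(1)\,.
\]
\end{theorem}

At $w=0$ this makes the invertibility theorems of \cite{Huang,Meszaros} quantitative. Since the shift may move with $N$, we also obtain a local version of the main theorem of \cite{HH}.

\begin{theorem}\label{thm:local}
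Let $d,w$ be as in Theorem~\ref{thm:digraph}, let $0<a<1/12$, and let $f\in C_c^2(\C)$. Then, in probability,
\[
 N^{2a}\int f\bigl(N^a(z-w)\bigr)\dd(\mu_A-\mu_d)(z)\longrightarrow0\,.
\]
\end{theorem}

The failure probabilities above come from a compactness argument and have no rate. In particular, we do not prove almost sure convergence. We also do not reach the expected bulk exponents, namely any $K>1$ and any $a<1/2$.

\subsection*{Other related works}
Convergence to the Brown measure for polynomials in Ginibre matrices was proved in degree two by Cook, Guionnet and Husson \cite{CGH}, and in all degrees by Han \cite{Han1}. Collins, Kitagawa, Miyagawa, Yuan and Zhong \cite{CKMYZ} treated all polynomials in GUE matrices. Han \cite{Han2} extended the weak convergence to entries with bounded densities. All of these results concern continuous ensembles, as does the result of Basak and Dembo on sums of Haar unitaries \cite{BD}.

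Among sparse discrete models, Sah, Sahasrabudhe and Sawhney \cite{SSS} proved the existence of the limiting law for independent entries. Adhikari and Dembo \cite{AD} analysed the Hermitization of $A-w$. Bordenave and Zhu \cite{BZ} recently bounded the second eigenvalue of the directed configuration model from below without using a limiting law.

\subsection{Outline of proof}
Three ideas are taken from \cite{HH}: reversing a transposition, growing the superlevel sets of a near-kernel vector, and testing its limit law against a colouring bound. Colouring bounds of this kind go back to Bowen \cite{Bowen} and to Backhausz and Szegedy \cite{BS1}, who applied them to almost eigenvectors in \cite{BS2}.

\subsubsection*{Linearization}
We replace $p_N-z$ by the coboundary operator $L$ of a sheaf on the Schreier graph of the permutations. This operator is block triangular, with blocks given by stable sheaves. For almost every $z$, each block either has a bounded inverse or is \emph{branching}, which forces the support of every kernel vector on the tree to grow exponentially.

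\subsubsection*{Algebraic anticoncentration}
For a branching sheaf, we show that finitely many columns of $L^{-1}$, suitably normalized, satisfy no approximate polynomial relation at a positive proportion of the vertices. The colouring bound says that a certain entropy inequality for their local limit is almost an equality. This yields triples $\xi,\xi',\xi+\xi'$ that are pairwise conditionally independent up to absolute continuity. The algebraic supports of such variables must be linear, and expansion then forces them to be the whole space.

\subsubsection*{The least singular value}
A transposition multiplies $\det L$ by $\det\Theta$, where $\Theta$ is a matrix of bounded size built from $L^{-1}$. Anticoncentration shows that $\|\Theta^{-1}\|$ is usually at most polynomial. The reverse transposition has the matrix $\Theta^{-1}$, so the same holds for $\|\Theta\|$. Two further uses of anticoncentration bound $\|L^{-1}\|$.

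\subsection*{Organization}
Section~\ref{sec:sheaves} contains the algebraic reductions, and Section~\ref{sec:inputs} the properties of the random graph. Anticoncentration is proved in Section~\ref{sec:anti}. Section~\ref{sec:small} proves Theorems~\ref{thm:small} and~\ref{thm:digraph}, and Section~\ref{sec:girko} proves Theorems~\ref{thm:brown} and~\ref{thm:local}.

\section{Sheaves, linearization, and branching}\label{sec:sheaves}

\subsection*{Notation}
Adding an unused generator if necessary, we assume $d\geq2$. The identity of $\FF$ is $o$. The letter $i$ ranges over $[d]=\{1,\dots,d\}$, the letter $h$ ranges over $\{\pm1,\dots,\pm d\}$, and $g_{-i}=g_i^{-1}$. A word $h_0h_1\cdots$ is reduced if $h_{j+1}\neq-h_j$ for all $j$.

A tuple $\sigma=(\sigma_1,\dots,\sigma_d)$ of permutations of $[N]$ defines a right action by $xg_i=\sigma_i(x)$, and matrices $(P_hf)(x)=f(xg_h)$. Its graph has an edge $(x,i)$ from $x$ to $xg_i$. Thus the half-edge $h$ at $x$ leads to $xg_h$. Distances ignore orientation.

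Vector spaces are complex and finite-dimensional, with fixed Hermitian norms $|\cdot|$. Duals, transposes and the pairing $\langle\cdot,\cdot\rangle$ are bilinear. We write $\|\cdot\|$ for $\ell^2$ and operator norms. For a function $v$ on $[N]$ and $\beta>0$, put $\|v\|_\beta=(N^{-1}\sum_x|v(x)|^\beta)^{1/\beta}$.

\subsection{Sheaves and duality}
Following Friedman \cite{Friedman}, a \emph{sheaf} $\cF$ consists of a vertex space $V$, edge spaces $E_i=E_{-i}$, and linear maps $\pi_h:V\to E_h$. Put $\chi(\cF)=\dim V-\sum_i\dim E_i$. For invertible $m\times m$ matrices $\mathbf U=(U_1,\dots,U_d)$, define
\[
 L(\mathbf U)=(\pi_i\otimes I-\pi_{-i}\otimes U_i)_{i\in[d]}:\ V\otimes\C^m\longrightarrow\bigoplus_iE_i\otimes\C^m\,.
\]
We write $L=L_\sigma$ when $U_i=P_i$. For $v:[N]\to V$ and an edge $e=(x,i)$,
\[
 (Lv)(e)=v^+(e)-v^-(e)\,,\qquad v^+(e)=\pi_iv(x)\,,\quad v^-(e)=\pi_{-i}v(xg_i)\,.
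\]
A \emph{section} is a function with $v^+=v^-$, on this graph or on the Cayley tree of $\FF$.

A subsheaf consists of subspaces $V'\subset V$ and $E_i'\subset E_i$ with $\pi_hV'\subset E_h'$. We call $\cF$ \emph{semistable} if $\chi(\cF)=0$ and all subsheaves have $\chi\leq0$. It is \emph{stable} if moreover $\cF\neq0$ and all proper nonzero subsheaves have $\chi<0$. Semistable sheaves form an abelian category whose simple objects are the stable sheaves \cite{King}. In particular, Schur's lemma applies to stable sheaves. Also, a subsheaf with $\chi=0$ of a direct sum of stable sheaves is a direct summand, and the quotient is isomorphic to a sum of some of the same stable sheaves.

A \emph{test tuple} is a tuple of permutation matrices, of any size, in which one nonzero entry has been multiplied by a number $\omega$ with $|\omega|=1$. We call $\cF$ \emph{nonresonant} if $L(\mathbf U)$ is invertible for every test tuple. Such a sheaf is semistable, because a subsheaf with $\chi>0$ would produce a kernel. It has no nonzero constant section.

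If $\cF$ is semistable, the map $(\pi_h)_h$ embeds $V$ as a half-dimensional subspace of $\mathbf E=\bigoplus_hE_h$. The \emph{dual} $\cF^\vee$ has edge spaces $E_i^*$ and vertex space
\[
 V^\vee=\Bigl\{(u_h)_h\in\mathbf E^*:\ \sum_h\operatorname{sgn}(h)\langle u_h,\pi_hv\rangle=0\text{ for all }v\in V\Bigr\}\,.
\]
Its maps are the coordinate projections, also denoted by $\pi_h$, and its operator is $L^\vee$. Note that $\cF^{\vee\vee}=\cF$.

\begin{lemma}\label{lem:dual}
Let $\cF$ be semistable. For $v:[N]\to V$ and $u:[N]\to V^\vee$,
\begin{equation}\label{eq:green}
 \sum_e\bigl(\langle (L^\vee u)(e),v^-(e)\rangle+\langle u^+(e),(Lv)(e)\rangle\bigr)=0\,.
\end{equation}
If $L$ is invertible, so is $L^\vee$, and $\|(L^\vee)^{-1}\|\leq C(1+\|L^{-1}\|)$. If $\cF$ is stable or nonresonant, so is $\cF^\vee$.
\end{lemma}

\begin{proof}
Summing the definition of $V^\vee$ over the vertices gives $\sum_e(\langle u^+,v^+\rangle-\langle u^-,v^-\rangle)=0$, which is \eqref{eq:green}. Hence $\|u^+\|\leq C\|L^{-1}\|\|L^\vee u\|$, and the norm bound follows since $u^-=u^+-L^\vee u$. The identity persists if, on one edge, $v^-$ is multiplied by $\omega$ and $u^-$ by $\omega^{-1}$. This proves the claim on nonresonance.

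For $\mathbf E'=\bigoplus_hE'_h$ with $E_i'=E_{-i}'\subset E_i$, a dimension count gives
\[
 \dim(V\cap\mathbf E')-\tfrac12\dim\mathbf E'=\dim(V^\vee\cap\mathbf E'^\perp)-\tfrac12\dim\mathbf E'^\perp\,.
\]
Stability means that the left side is negative whenever $0\neq\mathbf E'\neq\mathbf E$, so it passes to the dual.
\end{proof}

\subsection{Linearization}
Choose a finite set $B\subset\FF$ that contains $o$ and the support of $p$, and is connected in the tree with edges $\{g,g_ig\}$. Put $B_i=\{g\in B:g_ig\in B\}$, so that $\sum_i|B_i|=|B|-1$. Define a sheaf $\cF_z$ by
\begin{equation}\label{eq:lin}
 V=\Bigl\{v\in(\C^k)^B:\ \sum_gp_gv_g=zv_o\Bigr\}\,,\qquad E_i=(\C^k)^{B_i}\,,
\end{equation}
with $\pi_iv=(v_{g_ig})_{g\in B_i}$ and $\pi_{-i}v=(v_g)_{g\in B_i}$. Let $\mathcal N_p$ be the union of the spectra of $p(\mathbf U)$ over all test tuples. For fixed permutations and a fixed marked entry, these spectra fill a real semialgebraic set of dimension at most one. Hence $\mathcal N_p$ is Lebesgue null.

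\begin{lemma}\label{lem:lin}
Suppose that $z$ is not an eigenvalue of $\sum_gp_g$. Then $\chi(\cF_z)=0$, and $L(\mathbf U)$ is invertible whenever $p(\mathbf U)-z$ is. In particular, $\cF_z$ is nonresonant for $z\notin\mathcal N_p$. Moreover, $\|(p_N-z)^{-1}\|\leq C(1+\|L^{-1}\|)$, with $C$ locally bounded in $z$.
\end{lemma}

\begin{proof}
The linear map whose kernel is $V$ is onto $\C^k$, as one sees on constant vectors. Thus $\chi(\cF_z)=0$. If $L(\mathbf U)v=0$, then $v_{g_ig}=U_iv_g$ for $g\in B_i$. So $v$ is determined by $v_o$, and $p(\mathbf U)v_o=zv_o$.

Given $f:[N]\to\C^k$, let $v(x)$ be the orthogonal projection onto $V$ of $(f(xg))_{g\in B}$. The projection moves this vector by at most $C|((p_N-z)f)(x)|$, and the unprojected vectors satisfy all edge equations. Therefore $\|Lv\|\leq C\|(p_N-z)f\|$ and $\|f\|\leq\|v\|+C\|(p_N-z)f\|$.
\end{proof}

\subsection{Branching}
For a reduced word $\mathsf w=h_0\cdots h_R$ with $R\geq1$, let $\mathcal B(\mathsf w)$ be the space of $(v_1,\dots,v_R)\in V^R$ satisfying
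\begin{equation}\label{eq:bare}
 \pi_hv_j=0\quad(h\notin\{-h_{j-1},h_j\})\,,\qquad \pi_{h_j}v_j=\pi_{-h_j}v_{j+1}\quad(j<R)\,.
\end{equation}
We call a semistable sheaf \emph{branching} if it and its dual both have the following properties.
\begin{enumerate}[label=(B\arabic*)]
\item For every $v\neq0$, at least two of the vectors $\pi_hv$ are nonzero.
\item For some $R$, we have $\mathcal B(h_0\cdots h_R)=0$ for every reduced word.
\end{enumerate}
Property (B1) for the dual says that every $\pi_h$ is onto. On the Cayley tree, the edges on which a section of a branching sheaf is nonzero form a forest with no leaves and no $R$ consecutive vertices of degree two. Hence the support of a nonzero section has exponential growth.

\begin{lemma}\label{lem:thin}
If $\cF$ is stable and nonresonant but not branching, then $\sup_{N,\sigma}\|L_\sigma^{-1}\|<\infty$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:dual}, we may assume that (B1) or (B2) fails for $\cF$ itself. A vector violating (B1) spans, with its one nonzero image, a subsheaf with $\chi=0$. This subsheaf is $\cF$, and $L$ is a fixed multiple of a permutation matrix.

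Suppose that (B1) holds and (B2) fails. By (B1), restricting a solution of \eqref{eq:bare} to a subword is injective. The infinite reduced words all of whose finite subwords have $\mathcal B\neq0$ form a nonempty compact shift-invariant set, which contains a recurrent word. Choose a finite subword $\mathsf w$ of it with $\dim\mathcal B(\mathsf w)$ minimal, and then a subword $\mathsf w\mathsf w'\mathsf w$. Both restrictions $\mathcal B(\mathsf w\mathsf w'\mathsf w)\to\mathcal B(\mathsf w)$ are isomorphisms. Write $\mathsf w\mathsf w'=h_0\cdots h_{m-1}$ and $h_m=h_0$. An eigenvector of the resulting automorphism gives a nonzero solution $v_1,\dots,v_{m+1}$ of \eqref{eq:bare} with $v_{m+1}=\omega v_1$ and $\omega\neq0$.

Place $v_j$ at the vertex $j\in\mathbb Z/m\mathbb Z$ for $1\leq j\leq m$. Join $j$ to $j+1$ through the half-edge $h_j$, and complete these edges to permutations. We obtain a kernel vector for the tuple in which the last edge is multiplied by $\omega^{\pm1}$. Nonresonance therefore gives $|\omega|\neq1$.

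Now let $\sigma$ be arbitrary. For $f_1,\dots,f_m\in\C^N$,
\[
 L\sum_{j=1}^mv_j\otimes f_j=\sum_{j=1}^m\pi_{h_j}v_j\otimes Q_j\bigl(f_j-\omega_jP_{h_j}f_{j+1}\bigr)\,.
\]
Here $f_{m+1}=f_1$, each $Q_j$ is a signed permutation matrix, $\omega_m=\omega^{-1}$, and the other $\omega_j$ equal one. Since $|\omega|\neq1$, the cyclic system in parentheses has a uniformly bounded inverse. So $L$ has a uniformly bounded right inverse on the subsheaf spanned by the $v_j$ and the $\pi_{h_j}v_j$. This subsheaf then has $\chi\geq0$, so it equals $\cF$, for which $L$ is square.
\end{proof}

\section{Expansion, colourings, and tails}\label{sec:inputs}

From now on $\sigma_1,\dots,\sigma_d$ are independent and $\sigma_1$ is uniform. Each other $\sigma_i$ is either uniform or has the Ewens law, with weight proportional to $2^{-\#\text{cycles}}$. The Ewens law is needed only for digraphs of degree two. By \cite[Lemma~6.2]{HH}, an Ewens permutation can be coupled to a uniform one so that they differ at $O(\log N)$ points in expectation. We write $H$ for Shannon entropy.

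\begin{lemma}\label{lem:graph}
There are sets $\cG_N$ with $\Pp(\sigma\in\cG_N)\to1$ such that the following hold uniformly over $\sigma\in\cG_N$ as $N\to\infty$.
\begin{enumerate}[label=\textup{(G\arabic*)}]
\item For every $\eps>0$ there is $\delta>0$ such that, for large $N$, every set $S$ of at most $\delta N$ vertices spans at most $(1+\eps)|S|$ edges.
\item For fixed $M$, all but $o(N)$ of the balls of radius $M$ are trees.
\item For fixed $m$, all $c_1,\dots,c_d:[N]\to[m]$, and uniform $x\in[N]$,
\[
 H\bigl((c_i(x),c_i(xg_i^{-1}))_{i\in[d]}\bigr)\geq\sum_iH(c_i(x))-o(1)\,.
\]
\item For fixed noncommuting $g,g'\in\FF$ and all $S\subset[N]$,
\[
 |S\triangle Sg|+|S\triangle Sg'|\geq\tfrac12|S|(1-|S|/N)-o(N)\,.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
By a diagonal argument, it suffices to prove each assertion with probability $1-o(1)$ for fixed parameters. Under either law, $m$ prescribed values of a permutation occur with probability at most $(N-m)^{-m}$. With $m=\lfloor(1+\eps)s\rfloor+1$ and $s\leq N/(2d)$, a set of size $s$ violating (G1) exists with probability at most
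\[
 \binom Ns\binom{ds}m\Bigl(\frac{2s}N\Bigr)^m\leq\bigl(C(s/N)^\eps\bigr)^s\,.
\]
The sum over $s\leq\delta N$ is $o(1)$ if $\delta$ is small.

The other assertions are unaffected by changing $o(N)$ edges, so we may take all permutations uniform. Then (G2) holds because the expected number of cycles of a given length is bounded.

For (G3), fix a possible law $\nu$ of the $2d$-tuple, and let $\nu_i$ be the corresponding law of $c_i(x)$. At most $e^{NH(\nu)}$ assignments of tuples to vertices have empirical law $\nu$. Each is compatible with $\sigma_i$ with probability at most $\prod_a(N\nu_i(a))!/N!\leq(N+1)^me^{-NH(\nu_i)}$. There are polynomially many $\nu$, so a union bound applies.

For (G4), the elements $g,g'$ generate a free group of rank two. Thus $g+g^{-1}+g'+g'^{-1}$ has norm $2\sqrt3$ on $\ell^2(\FF)$ \cite{Kesten}. By the strong convergence theorem of Bordenave and Collins \cite{BC}, the norm of the corresponding matrix on the complement of the constants tends to $2\sqrt3$ in probability. Test it on the centred indicator of $S$ and use $4-2\sqrt3>1/2$.
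\end{proof}

We write $\cF_N\to\cF$ if the sheaves have the same spaces and their maps converge. If they are semistable, then also $\cF_N^\vee\to\cF^\vee$, after identifying the vertex spaces by orthogonal projection. A set of edges is \emph{$M$-separated} if the balls of radius $M$ around them are disjoint trees. The next lemma extends the argument of \cite[Lemma~5.3]{HH}.

\begin{lemma}\label{lem:tail}
Let $\cF_N\to\cF$ with $\cF$ branching, and let $\beta>0$ be sufficiently small in terms of $\cF$. For every $\ell$ there are $M,C_*,C$ such that the following holds for large $N$ and $\sigma\in\cG_N$, with $L$ the operator of $\cF_N$. Suppose that $Lv$ is supported on a set $D$ of at most $\ell$ edges, and that
\begin{equation}\label{eq:alt}
 D\text{ is $M$-separated}\qquad\text{or}\qquad\|v\|_\infty\geq C_*\|Lv\|_\infty\,.
\end{equation}
Then $\|v\|_{2\beta}\leq C\|v\|_\beta$.
\end{lemma}

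\begin{proof}
Properties (B1) and (B2) assert the injectivity of finitely many linear maps. So there is $c_1\in(0,1)$, depending only on $\cF$, such that for large $N$
\begin{equation}\label{eq:leaf}
 |\pi_hv|\leq|v|/c_1\,,\qquad\max_{h'\neq h}|\pi_{h'}v|\geq c_1|v|\qquad(v\in V)\,,
\end{equation}
and such that, for any $v_1,\dots,v_R$, some equation in \eqref{eq:bare} fails by at least $c_1|v_1|$. Fix $a>0$ with $2a/c_1<(c_1^2/2)^R$, and put $S_t=\{x:|v(x)|>t\}$.

Let $b$ be the number of edges on which $|Lv|>at$, and consider the graph induced on $S_{at}$. Let $x\in S_t$ be at distance more than $R$ from those $b$ edges. This excludes at most $C_1b$ vertices, where $C_1=2(2d)^{R+1}$. By \eqref{eq:leaf}, there is a non-backtracking path with $R$ vertices starting at $x$, each of which has two path half-edges with values of norm at least $(c_1^2/2)^Rt$. The matching equations in \eqref{eq:bare} hold along it up to $at<c_1t$. So one of its vertices has a third half-edge with a value of norm at least $c_1t$. By the choice of $a$, all these half-edges lead into $S_{at}$. Thus $x$ has degree at least two and is within distance $R$ of a vertex of degree at least three.

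Put $c_2=(2d)^{-R-1}$ and take $\delta$ from (G1) with $\eps=c_2/4$. If $|S_{at}|\leq\delta N$, then
\[
 \frac{c_2}2|S_{at}|\geq\sum_{x\in S_{at}}(\deg x-2)\geq c_2(|S_t|-C_1b)-2(|S_{at}|-|S_t|+C_1b)\,.
\]
Hence $|S_{at}|\geq\gamma^2(|S_t|-C_1b)$, where $\gamma^2=(2+c_2)/(2+c_2/2)>1$. For $M$ large in terms of $\ell$, we conclude that
\begin{equation}\label{eq:growth}
 |S_{at}|\geq\gamma|S_t|\qquad\text{if }|S_{at}|\leq\delta N\text{ and either }b=0\text{ or }|S_t|\geq M\,.
\end{equation}

Let $v\neq0$. We claim that $|S_{t_0}|\geq M$ for $t_0=c\|v\|_\infty$, with a constant $c>0$. If $\|v\|_\infty\geq C_*\|Lv\|_\infty$ and $C_*$ is large, this follows from boundedly many uses of \eqref{eq:growth} with $b=0$. Otherwise $D$ is $M$-separated, and an edge maximizing $|Lv|$ has an endpoint where $|v|\geq c_1\|v\|_\infty/(2C_*)$. Starting there and moving away from that edge, \eqref{eq:leaf} gives a path with $M$ distinct vertices as required.

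Let $t_j=a^jt_0$, and let $J$ be the first index with $|S_{t_J}|>\delta N$. By \eqref{eq:growth}, it exists and $|S_{t_j}|\leq\delta N\gamma^{j+1-J}$ for $j<J$. Therefore $\|v\|_\beta\geq\delta^{1/\beta}t_J$ and
\[
 \|v\|_{2\beta}^{2\beta}\leq Ct_J^{2\beta}\sum_{m\geq0}(a^{-2\beta}\gamma^{-1})^m\,.
\]
The series converges when $a^{-2\beta}<\gamma$.
\end{proof}

\section{Algebraic anticoncentration}\label{sec:anti}

Until Subsection~\ref{subsec:finite}, $\cF$ is a nonzero finite direct sum of stable branching sheaves. A random section $X=(X(g))_{g\in\FF}$ on the Cayley tree is \emph{admissible} if its law is invariant under left translations and the following hold.
\begin{enumerate}[label=(P\arabic*)]
\item $\E\log(1+|X(o)|)<\infty$.
\item For all Borel maps $c_i=c_{-i}$ from $E_i$ to a countable set,
\[
 H\bigl((c_h(\pi_hX(o)))_h\bigr)\geq\sum_iH\bigl(c_i(\pi_iX(o))\bigr)\,.
\]
\item An event invariant under a nonabelian subgroup of $\FF$ has probability zero or one.
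\end{enumerate}
The image of an admissible section in a quotient sheaf with $\chi=0$ is admissible.

\begin{theorem}\label{thm:anti}
Let $X$ be admissible, and suppose that some nonzero polynomial on $V$ vanishes at $X(o)$ with positive probability. Then the image of $X$ in some nonzero quotient sheaf with $\chi=0$ is almost surely a deterministic constant.
\end{theorem}

Put $W=V^*$. Since $\pi_h$ is onto, $W_h=\pi_h\T E_h^*\subset W$ is a copy of $E_h^*$. This gives isomorphisms $t_h:W_h\to W_{-h}$ with
\begin{equation}\label{eq:transport}
 \langle\phi,X(g)\rangle=\langle t_h\phi,X(gg_h)\rangle\,,\qquad\phi\in W_h\,.
\end{equation}
Let $\cL$ be the smallest family of subspaces of $W$ that contains $0$, $W$ and the $W_h$, and is closed under sums, intersections, and the maps $T\mapsto t_hT$ for $T\subset W_h$. It is a countable modular lattice.

\subsection{Submodular functions}
A function $\rho$ on subspaces is \emph{submodular} if $\rho(T+T')+\rho(T\cap T')\leq\rho(T)+\rho(T')$, and \emph{modular} if equality always holds. We call it \emph{invariant} if $\rho(0)=0$ and $\rho(t_hT)=\rho(T)$ for $T\subset W_h$. Put
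\[
 f(\rho)=\rho(W)-\sum_i\rho(W_i)\,.
\]
We allow values in any nonzero totally ordered real vector space. The following is a Harder--Narasimhan argument, similar to the use of critical subspaces in \cite{BCCT}.

\begin{lemma}\label{lem:HN}
Let $\rho$ be invariant and submodular, either on $\cL$ or on all subspaces of $W$. Then $f(\rho)\leq0$. If $f(\rho)=0$, then $\rho$ is modular on $\cL$, and there are a value $\lambda_1$ and a subspace $S_1\neq0$ in the domain of $\rho$ with the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item We have $\rho(T)\geq\lambda_1\dim T$ for all $T$, with equality if $T=S_1$, or if $T\in\cL$ and $T\subset S_1$.
\item The annihilator $S_1^\perp$ is the vertex space of a subsheaf with $\chi=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\rho_\lambda=\rho-\lambda\dim$. Call $T$ \emph{$\lambda$-minimal} if $\rho_\lambda(T)\leq\rho_\lambda(T')$ for all $T'\subset T$. Submodularity then gives $\rho_\lambda(T+T'')\leq\rho_\lambda(T'')$ for every $T''$. Hence sums of $\lambda$-minimal subspaces are $\lambda$-minimal, and there is a largest one, $S_\lambda$. Every subspace contains a $\lambda$-minimal one with no larger value, so $S_\lambda$ is the largest minimizer of $\rho_\lambda$.

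The subspace $S_\lambda$ increases with $\lambda$. It therefore runs through a flag $0=S_0\subsetneq\dots\subsetneq S_m=W$, and jumps to $S_j$ at $\lambda_j=(\rho(S_j)-\rho(S_{j-1}))/\dim(S_j/S_{j-1})$. Since $S_{j-1}$ also minimizes $\rho_{\lambda_j}$,
\[
 \rho(T\cap S_j)-\rho(T\cap S_{j-1})\geq\rho(T\cap S_j+S_{j-1})-\rho(S_{j-1})\geq\lambda_j\dim\frac{T\cap S_j}{T\cap S_{j-1}}\,.
\]
Let $\bar\rho(T)$ be the sum over $j$ of the right side. Then $\rho\geq\bar\rho\geq\lambda_1\dim$, and $\rho=\bar\rho$ on the flag.

The same construction inside $W_h$ gives subspaces $S_{h,\lambda}\subset S_\lambda\cap W_h$ with $t_hS_{h,\lambda}=S_{-h,\lambda}$. The annihilators of $S_\lambda$ and the $S_{i,\lambda}$ thus form a subsheaf, whose characteristic $\chi_\lambda$ is nonpositive. List the jump points of all these flags as $\lambda^1<\dots<\lambda^s$. Summation by parts gives
\begin{equation}\label{eq:parts}
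 \rho(W)=\lambda^1\dim W+\sum_{a<s}(\lambda^{a+1}-\lambda^a)\codim S_{\lambda^a}\,,
\end{equation}
and likewise for each $W_h$. Since $\chi(\cF)=0$, we obtain $f(\rho)=\sum_{a<s}(\lambda^{a+1}-\lambda^a)\chi_{\lambda^a}\leq0$.

Suppose $f(\rho)=0$. Then every $\chi_\lambda$ vanishes, which proves (ii), and each of these subsheaves is a direct summand. All members of $\cL$ are preserved by the transposes of endomorphisms of $\cF$, so they split along this decomposition. Consequently $S_{h,\lambda}=S_\lambda\cap W_h$, and $T\mapsto\dim(T\cap S_\lambda)$ is invariant and modular on $\cL$. The same is then true of $\bar\rho$, and \eqref{eq:parts} for $W_h$ gives $\rho(W_h)=\bar\rho(W_h)$.

The function $\rho-\bar\rho$ is nonnegative, invariant and submodular on $\cL$. Its zeros include $0$, $W$ and the $W_h$, and are closed under the operations defining $\cL$. Hence $\rho=\bar\rho$ on $\cL$, which proves the remaining claims.
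\end{proof}

\subsection{Prime intervals}
An interval $[T,T']$ of $\cL$, with $T\subsetneq T'$, is \emph{prime} if no member lies strictly between its ends. The intervals $[T\cap T',T]$ and $[T',T+T']$ are \emph{perspective}. Perspectivity generates an equivalence relation on prime intervals, whose classes we simply call \emph{classes}. By the Jordan--H\"older theorem for modular lattices, the number of intervals of a given class in a maximal chain from $0$ to $T$ depends only on $T$, and is modular in $T$. In particular, there are finitely many classes.

A \emph{diamond} consists of distinct $T_1,T_2,T_3\in\cL$ with a common pairwise intersection $T_0$ and a common pairwise sum, such that the intervals $[T_0,T_j]$ are prime.

Consider pairs $(g,I)$ with $g\in\FF$ and $I$ prime. Join $(g,I)$ to $(g,I')$ if $I$ and $I'$ are perspective, and to $(gg_h,t_hI)$ if $I$ lies below $W_h$. The group $\FF$ permutes the connected components by left multiplication.

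\begin{lemma}\label{lem:prime}
Every component $\cC$ has a nonabelian stabilizer. It contains a pair of the form $(g,[0,T])$, and a pair $(g',[T_0,T_1])$ coming from a diamond.
\end{lemma}

\begin{proof}
Let $u_g(T)$ count the intervals $I$ with $(g,I)\in\cC$ in a maximal chain from $0$ to $T$. By modularity there is a largest $Z_g\in\cL$ with $u_g(Z_g)=0$. We have $t_h(Z_g\cap W_h)=Z_{gg_h}\cap W_{-h}$, that is, $\pi_hZ_g^\perp=\pi_{-h}Z_{gg_h}^\perp$. So every vector of $Z_g^\perp$ extends to a section with values in these annihilators. The set $\Sigma$ of vertices met by $\cC$ equals $\{g:Z_g^\perp\neq0\}$. It therefore supports a nonzero section and has exponential growth. Since there are finitely many classes, the stabilizer has finitely many orbits on $\Sigma$. It cannot be cyclic, so it is nonabelian.

Let $\mathcal O$ be the set of intervals occurring in $\cC$, and let $u(T)$ count those in a maximal chain from $0$ to $T$. Then $u$ is invariant and modular, so Lemma~\ref{lem:HN} applied to $\pm u$ gives $f(u)=0$. For $\rho=-u$ we have $\lambda_1<0$, since $u(W)>0$. A minimal nonzero $T\in\cL$ inside $S_1$ has $u(T)=-\lambda_1\dim T>0$. Hence $[0,T]\in\mathcal O$.

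Suppose that no interval of $\mathcal O$ comes from a diamond. For $I=[T,T']\in\mathcal O$, let $J\in\cL$ be minimal with $J\subset T'$ and $J\not\subset T$. Then $J_*=J\cap T$ contains every member of $\cL$ strictly below $J$, and $[J_*,J]$ is perspective to $I$.

We claim that $J$ is unique. Given a second choice $J'$, put
\[
 T_0=J_*+J'_*\,,\qquad T_1=T_0+J\,,\qquad T_2=T_0+J'\,.
\]
Both $[T_0,T_1]$ and $[T_0,T_2]$ are perspective to $I$. If $T_1=T_2$, then $J'\subset J+J'_*$, so $J'=(J\cap J')+J'_*=J'_*$, which is absurd. Hence $T_1$, $T_2$ and $T\cap(T_1+T_2)$ form a diamond, contrary to assumption.

By uniqueness, perspective intervals have the same $J$. The classes in $\mathcal O$ thus correspond to a finite set of subspaces $J$. Each class occurs at most once in a chain, and occurs below $T$ exactly when $J\subset T$. Form a graph on this set, with an edge labelled $g_i$ from $J$ to $t_iJ$ whenever $J\subset W_i$. It is connected and has $u(W)$ vertices and $\sum_iu(W_i)$ edges. These numbers agree because $f(u)=0$, so its fundamental group is cyclic. But the stabilizer of $\cC$ is conjugate to the group of labels of closed walks at a vertex. This contradicts the first paragraph.
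\end{proof}

\subsection{Entropy and conditional independence}
Let $X$ be admissible. For $T\subset W$, let $X_T$ be the restriction of $X(o)$ to $T$, written in a fixed real basis. For a random vector $Y\in\R^m$, put $[Y]_n=\lfloor2^n(Y+\theta)\rfloor$, where $\theta$ is uniform on $[0,1)^m$. Each vector receives its own independent shift, the same for all $n$, and entropies are conditional on the shifts. Put $H_n(T)=H([X_T]_n)$. By (P1), $H_n(T)=O(n+1)$.

\begin{lemma}\label{lem:entropy}
\begin{enumerate}[label=\textup{(\roman*)}]
\item For $T,T'\in\cL$, the conditional mutual information $I(X_T;X_{T'}\mid X_{T\cap T'})$ is finite.
\item If $\liminf_nH_n(W)/n=0$, then all these mutual informations vanish.
\item If $\langle\phi,X(o)\rangle$ is carried by a countable set for some $\phi\neq0$, then the image of $X$ in some nonzero quotient sheaf with $\chi=0$ satisfies the hypothesis of \textup{(ii)}.
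\end{enumerate}
\end{lemma}

\begin{proof}
If $Z$ is a fixed linear function of $(Y_1,\dots,Y_m)$, then for all $j\geq1$,
\begin{equation}\label{eq:round}
 H\bigl([Z]_n\bigm|([Y_a]_n)_a\bigr)\leq\min\Bigl\{C,\ \sum_a\bigl(H([Y_a]_{n+j})-H([Y_a]_n)\bigr)+Cj2^{-j}\Bigr\}\,.
\end{equation}
Indeed, the $[Y_a]_n$ leave boundedly many values for $[Z]_n$. Because of the random shift, the $[Y_a]_{n+j}$ predict it with probability $1-O(2^{-j})$, and Fano's inequality applies.

Write $I_n=I([X_T]_n;[X_{T'}]_n\mid[X_{T\cap T'}]_n)$. Up to finitely many errors of the form \eqref{eq:round}, the chain rule, \eqref{eq:transport} and (P2) give
\begin{equation}\label{eq:approx}
\begin{gathered}
 H_n(T)+H_n(T')-H_n(T+T')-H_n(T\cap T')=I_n\geq0\,,\\
 H_n(t_hT)=H_n(T)\quad(T\subset W_h)\,,\qquad f(H_n)\geq0\,.
\end{gathered}
\end{equation}
Fix a nonprincipal ultrafilter on the integers. View $(H_n(T))_n$ in the ultrapower of $\R$ modulo its finite elements, which is a totally ordered vector space. There \eqref{eq:approx} is exact. By Lemma~\ref{lem:HN} this function is modular on $\cL$, so $\liminf_nI_n<\infty$.

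For $m\leq n$, we have $I([X_T]_m;[X_{T'}]_m\mid[X_{T\cap T'}]_n)\leq I_n$. Let $n\to\infty$, using martingale convergence, and then let $m\to\infty$. This gives
\begin{equation}\label{eq:lsc}
 I(X_T;X_{T'}\mid X_{T\cap T'})\leq\liminf_nI_n\,,
\end{equation}
and proves (i).

For (ii), enumerate $\cL$ as $T^1,T^2,\dots$. The sum $\Sigma_j(n)=\sum_{a\leq j}H_n(T^a)$ is nondecreasing in $n$, and is at most $jH_n(W)+C_j$. So there is $n_j\geq j$ with $\Sigma_j(n_j+j)-\Sigma_j(n_j)\leq1/j$. By \eqref{eq:round}, all errors in \eqref{eq:approx} for members of $\cL$ tend to zero along $(n_j)$. Repeat the argument with $(H_{n_j}(T))_j$ in the ultrapower modulo infinitesimals. The right side of \eqref{eq:lsc} is now zero.

For (iii), let $\rho(T)\geq0$ be the ultrafilter limit of $H_n(T)/n$, for all subspaces $T$. It is invariant and submodular, with $f(\rho)\geq0$. If $m$ atoms of $\langle\phi,X(o)\rangle$ carry mass $1-\eps$, then $H_n(\C\phi)\leq H_0(\C\phi)+\log(m+1)+2\eps n$. Thus $\rho(\C\phi)=0$. Lemma~\ref{lem:HN} gives $\lambda_1\leq0$, so $\rho(S_1)=0$. Take the quotient with vertex space $V/S_1^\perp$.
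\end{proof}

\subsection{Proof of the anticoncentration theorem}
Call a measure \emph{generic} on an irreducible complex affine variety $Y$ if it is carried by $Y$ and gives mass zero to every proper subvariety. By induction on dimension, a probability measure $\nu$ on an affine space is uniquely a countable sum of mutually singular nonzero measures, generic on distinct irreducible varieties. This assigns a variety $Y_\nu(x)\ni x$ to $\nu$-almost every $x$.

Equivalently, draw an independent infinite sample from $\nu$. Almost surely, $Y_\nu(x)$ is the smallest variety through $x$ defined over the algebraic closure of the field generated by the sample. This description supplies the measurability needed for conditional laws. We use two properties.
\begin{enumerate}[label=(\alph*)]
\item If $\nu'\ll\nu$, then $Y_{\nu'}=Y_\nu$ holds $\nu'$-almost everywhere.
\item For $\nu\otimes\nu'$-almost every $(x,x')$, the variety $Y_{\nu*\nu'}(x+x')$ is the Zariski closure of $Y_\nu(x)+Y_{\nu'}(x')$.
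\end{enumerate}
The first is immediate from uniqueness. The second holds because products of generic measures are generic, by Fubini's theorem, and so are their images under dominant maps.

\begin{proof}[Proof of Theorem~\ref{thm:anti}]
For a prime interval $I=[T,T']$, let $\nu$ be the conditional law of $X_{T'}$ given $X_T$. It lives on an affine space with direction $(T'/T)^*$. Put
\[
 \sU_I=Y_\nu(X_{T'})-X_{T'}\subset(T'/T)^*\,.
\]
This is a random variety through the origin and a function of $X(o)$. Let $\sU_I(g)$ be the same function of $X(g)$.

By Lemma~\ref{lem:entropy}(i), given $X_{T\cap T'}$, the joint law of $X_T$ and $X_{T'}$ is absolutely continuous with respect to the product of its marginals, for all $T,T'\in\cL$. Property (a) shows that perspective intervals have the same variety almost surely, under the canonical identification of their directions. By \eqref{eq:transport}, $\sU_I(g)$ and $\sU_{t_hI}(gg_h)$ also agree. Hence any two varieties along a component differ by a deterministic linear isomorphism.

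\smallskip\noindent\emph{Linearity.}
Consider a diamond and condition on $X_{T_0}$. In suitable coordinates on the fibres, $X_{T_1},X_{T_2},X_{T_3}$ are $\xi,\xi',\xi+\xi'$. Each pair of these has a law absolutely continuous with respect to the product of its marginals. Write $\sU_j=\sU_{[T_0,T_j]}$. Properties (a) and (b) give
\[
 \sU_3=\overline{\sU_1+\sU_2}\,,\qquad\sU_1=\overline{\sU_3-\sU_2}\,,\qquad\sU_2=\overline{\sU_3-\sU_1}\,.
\]
All three contain zero, so they coincide and form an algebraic subgroup, which is a linear subspace. (This is an elementary case of the group configuration argument of model theory.) By Lemma~\ref{lem:prime}, every $\sU_I$ is almost surely a linear subspace.

\smallskip\noindent\emph{Constancy.}
Let $I=[0,T]$ be prime. There is no conditioning in this case, so $\sU_I$ takes countably many values. For $\gamma$ in the stabilizer of the component of $(o,I)$, the subspace $\sU_I(\gamma)$ is a deterministic invertible linear image of $\sU_I$. The stabilizer therefore permutes the finitely many events $\{\sU_I=U\}$ of maximal probability. A subgroup of finite index fixes each of them, and it is nonabelian by Lemma~\ref{lem:prime}. By (P3), $\sU_I$ is deterministic. By Lemma~\ref{lem:prime} again, this extends to all prime intervals.

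\smallskip\noindent\emph{Conclusion.}
If every $\sU_I$ were the whole direction space, Fubini's theorem along a maximal chain would make the law of $X(o)$ generic on $V$. This contradicts the hypothesis. Hence some $\sU_I$ is proper, and by Lemma~\ref{lem:prime} we may take $I=[0,T]$. If $0\neq\phi\in T$ annihilates $\sU_I$, then $\langle\phi,X(o)\rangle$ is carried by a countable set.

Pass to the quotient given by Lemma~\ref{lem:entropy}(iii), with its own lattice. By part (ii), perspective intervals now have identical conditional laws. In a diamond, $\xi,\xi',\xi+\xi'$ are pairwise conditionally independent. Writing $\xi=(\xi+\xi')-\xi'$, the conditional characteristic functions satisfy $\varphi_\xi=\varphi_\xi|\varphi_{\xi'}|^2$. So $|\varphi_{\xi'}|=1$ near zero, and $\xi'$ is conditionally constant. By symmetry the same holds for $\xi$. Lemma~\ref{lem:prime} extends this to every prime interval. Following a maximal chain, we find that $X(o)$ is deterministic in the quotient.
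\end{proof}

\subsection{Return to the finite graph}\label{subsec:finite}
Let $\cF$ now be stable and branching, with no nonzero constant section. By Lemma~\ref{lem:dual} with $N=1$, the same holds for $\cF^\vee$. Let $\cF_N\to\cF$ be semistable, fix $\beta$ as in Lemma~\ref{lem:tail} for both $\cF$ and $\cF^\vee$, and fix $\ell$.

For $\sigma\in\cG_N$, let $\cK$ and $\cK^\vee$ be spaces of functions from $[N]$ to $V$ and $V^\vee$, of fixed dimensions $n$ and $n'$. We assume that their elements satisfy the hypotheses of Lemma~\ref{lem:tail} for $\cF_N$ and $\cF_N^\vee$, respectively. If $\cF\cong\cF^\vee$, we also assume that one of the two spaces is zero.

Choose a basis $v^1,\dots,v^n$ of $\cK$ that maximizes the modulus of the determinant subject to $\|v^b\|_\beta\leq1$. Comparing with the basis in which one vector is replaced gives
\begin{equation}\label{eq:auerbach}
 \Bigl\|\sum_bc_bv^b\Bigr\|_\beta\geq\max_b|c_b|\,.
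\end{equation}
Do the same for $\cK^\vee$. Let $\Xi(x)\in\mathbf V=V^n\oplus(V^\vee)^{n'}$ list the values of all basis vectors at $x$.

\begin{proposition}\label{prop:finite}
Let $\delta_N\to0$, and let $Z_N\subset\mathbf V$ be algebraic hypersurfaces of bounded degree. Then, uniformly over all the above choices,
\[
 \#\{x:\operatorname{dist}(\Xi(x),Z_N)\leq\delta_N\}=o(N)\,.
\]
In particular, for large $N$, if $\Lambda$ is linear and $|\Lambda\Xi(x)-b|\leq t$ for at least $N/4$ vertices $x$, then $\|\Lambda\|\leq Nt$.
\end{proposition}

\begin{proof}
Suppose that the count is at least $cN$ along a subsequence. By Lemma~\ref{lem:tail}, $\|\Xi\|_{2\beta}\leq C$. Passing to a further subsequence, $(\Xi(xg))_{g\in\FF}$ with uniform $x$ converges in law to an invariant process $X$. The edge equations fail on boundedly many edges, so $X$ is a section of $\cF^{n}\oplus(\cF^\vee)^{n'}$.

Property (P1) follows from the moment bound. Property (G3) gives (P2) for finite colourings whose cells have null boundaries. Approximation in probability extends it to all finite colourings, and truncation extends it to countable ones. Similarly, (G4) passes to cylinder events with null boundary and then to all events, giving (P3).

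Normalize defining polynomials of $Z_N$ to have coefficient norm one, and let $Q\neq0$ be a subsequential limit. By tightness, $\Pp(Q(X(o))=0)\geq c$. By Theorem~\ref{thm:anti}, the image of $X$ under some nonzero morphism to $\cF$ or $\cF^\vee$ is a constant section, hence zero. By Schur's lemma, this image is a nontrivial linear combination of the components coming from just one of $\cK$ and $\cK^\vee$. On the other hand, \eqref{eq:auerbach} and the uniform integrability provided by $\|\Xi\|_{2\beta}\leq C$ show that its $\beta$th moment is positive. This is a contradiction.

If $\|\Lambda\|>Nt$, the stated inequality places $\Xi(x)$ within distance $1/N$ of an affine hyperplane independent of $x$. This proves the last assertion.
\end{proof}

\section{The least singular value}\label{sec:small}

\begin{theorem}\label{thm:sheaf}
Let $\cF$ be stable and branching, with $E_1\neq0$ and no nonzero constant section. Let $\cF_N\to\cF$, and suppose that the operator $L$ of $\cF_N$ is invertible for every tuple of permutations of $[N]$. If $\cF\cong\cF^\vee$, suppose also that $\cF_N=\cF$. Then there is $K=K(\cF)$ such that $\Pp(\|L^{-1}\|\geq N^K)=o(1)$.
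\end{theorem}

\subsection{The transposition matrix}
For edges $e,e'$ and $v=L^{-1}(\xi\delta_{e'})$, put $G(e,e')\xi=\frac12(v^+(e)+v^-(e))$. Then $v^\pm(e)=G(e,e')\xi\pm\frac12\mathbf 1_{\{e=e'\}}\xi$. Define $G^\vee$ in the same way. Identity \eqref{eq:green} becomes
\begin{equation}\label{eq:recip}
 G(e,e')\T=-G^\vee(e',e)\,.
\end{equation}
In the arguments of $G$ and $\delta$, we abbreviate the edge $(x,1)$ to $x$.

For $x\neq y$, replace $\sigma_1$ by $\sigma_1\circ(x\,y)$. The new operator is $L'=L+\mathsf A\mathsf B$, where $\mathsf A\xi=\xi\delta_x-\xi\delta_y$ and $\mathsf Bv=v^-(x,1)-v^-(y,1)$. Put
\[
 \Theta(x,y)=I+\mathsf BL^{-1}\mathsf A=G(x,x)+G(y,y)-G(x,y)-G(y,x)\,.
\]
This matrix is invertible, since $\det\Theta=\det L'/\det L$. For the reverse transposition, $\mathsf B$ changes sign, and Woodbury's formula gives the matrix $I-\mathsf B(L')^{-1}\mathsf A=\Theta^{-1}$. As $\sigma_1$ is uniform,
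\begin{equation}\label{eq:reverse}
 \Theta(x,y)\overset{d}{=}\Theta(x,y)^{-1}\,.
\end{equation}

Self-duality imposes a symmetry on $\Theta$. If $\cF\not\cong\cF^\vee$, put $J=I$ and $\cS=\operatorname{End}(E_1)$. Otherwise, let $J_i:E_i\to E_i^*$ be the edge maps of an isomorphism. Their defining property is that $\sum_h\operatorname{sgn}(h)\langle J_{|h|}\pi_hv,\pi_hv'\rangle$ vanishes on $V\times V$, so the $J_i\T$ also define an isomorphism. By Schur's lemma, $J_i\T=\epsilon J_i$ with $\epsilon=\pm1$. Put $J=J_1$, and let $\cS$ be the space of maps $Y:E_1\to E_1^*$ with $Y\T=-\epsilon Y$. Since $G^\vee(x,y)=JG(x,y)J^{-1}$, identity \eqref{eq:recip} gives $JG(y,x)=-\epsilon(JG(x,y))\T$.

In both cases,
\begin{equation}\label{eq:theta}
 J\Theta(x,y)=D(x)+D(y)-Y(x,y)\,,
\end{equation}
where $D(x)=JG(x,x)$ and $Y(x,y)$ belong to $\cS$, and
\begin{equation}\label{eq:Y}
 Y(x,y)=\begin{cases}G(x,y)-G^\vee(x,y)\T\,,&\cF\not\cong\cF^\vee\,,\\ JG(x,y)-\epsilon(JG(x,y))\T\,,&\cF\cong\cF^\vee\,.\end{cases}
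\end{equation}
In particular, $\cS$ contains an invertible matrix. Every $Y\in\cS$ is within operator distance $\smin(Y)$ of a singular element of $\cS$. This follows from the singular value decomposition, or from its symmetric and skew-symmetric forms due to Takagi and Youla.

\subsection{Proof of the polynomial bound}
\begin{proof}[Proof of Theorem~\ref{thm:sheaf}]
Take $\beta$ from Subsection~\ref{subsec:finite} and put $\kappa=1/\beta$, so that $\|v\|_\infty\leq N^\kappa\|v\|_\beta$. Put $\ell=\dim\cS+1$ and $t=N^{-\kappa-1}$, and take $M,C_*$ from Lemma~\ref{lem:tail}.

\smallskip\noindent\emph{Step 1: $\Theta$ is rarely almost singular.}
Consider
\[
 Z=\{(Y_1,\dots,Y_\ell)\in\cS^\ell:\ \text{for some }D\in\cS,\ \det(D+Y_j)=0\text{ for all }j\}\,.
\]
Its dimension is at most $\dim\cS+\ell(\dim\cS-1)<\ell\dim\cS$, so it lies in a fixed hypersurface.

Fix $\sigma\in\cG_N$ and $M$-separated edges $(y_1,1),\dots,(y_\ell,1)$. Let $\cK$ be spanned by the functions $L^{-1}(\xi\delta_{y_j})$, with $\xi\in E_1$ and $j\leq\ell$. Define $\cK^\vee$ likewise if $\cF\not\cong\cF^\vee$, and put $\cK^\vee=0$ otherwise. For $x\notin\{y_j\}$, formula \eqref{eq:Y} gives
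\[
 (Y(x,y_j))_{j\leq\ell}=\Lambda\Xi(x)
\]
with a linear map $\Lambda:\mathbf V\to\cS^\ell$ independent of $x$.

We claim that $\Lambda$ has a right inverse of norm at most $CN^\kappa$. Let $\xi$ run through a fixed basis of $E_1$, and let $\mathsf M$ be the square matrix expressing the functions $L^{-1}(\xi\delta_{y_j})$ in the normalized basis $(v^b)$. The entries of $\mathsf M^{-1}$ are coordinates of the $Lv^b$, so they are $O(N^\kappa)$. On $V^n\subset\mathbf V$, the map $\Lambda$ is $\mathsf M\otimes\pi_1$ followed by a fixed surjection onto $\cS^\ell$. Since $\pi_1$ is onto, the claim follows.

Suppose $\smin(\Theta(x,y_j))\leq t$ for all $j$. By \eqref{eq:theta}, the point $(D(y_j))_j-\Lambda\Xi(x)$ is within $Ct$ of $Z$. So $\Xi(x)$ is within $C/N$ of a hypersurface of bounded degree that does not depend on $x$. By Proposition~\ref{prop:finite}, this happens for $o(N)$ vertices $x$.

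Let $q(x)$ be the proportion of $y\neq x$ with $\smin(\Theta(x,y))\leq t$. Independent uniform $y_1,\dots,y_\ell$ are $M$-separated with probability $1-o(1)$, by (G2). Hence $N^{-1}\sum_xq(x)^\ell=o(1)$, and therefore $N^{-1}\sum_xq(x)=o(1)$. Together with \eqref{eq:reverse}, this shows that for uniform distinct $x,y$,
\[
 \Pp\bigl(\|\Theta(x,y)\|\geq1/t\bigr)=\Pp\bigl(\smin(\Theta(x,y))\leq t\bigr)=o(1)\,.
\]
By Markov's inequality, we may henceforth assume that $\sigma\in\cG_N$ and that $\|\Theta(x,y)\|\leq1/t$ for all but $o(N^2)$ pairs.

\smallskip\noindent\emph{Step 2: differences of columns.}
All but $o(N)$ vertices $y$ satisfy $\|\Theta(x,y)\|\leq1/t$ for at least $3N/4$ values of $x$. Fix such a vertex $y_0$ whose ball of radius $M+1$ is a tree. For all but $o(N)$ vertices $y$, the edges $(y,1),(y_0,1)$ are $M$-separated and, by \eqref{eq:theta},
\[
 \|Y(x,y)-Y(x,y_0)-D(y)+D(y_0)\|\leq C/t
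\]
for at least $N/4$ vertices $x\notin\{y,y_0\}$.

Now let $\cK$ consist of the functions $L^{-1}(\xi\delta_y-\xi\delta_{y_0})$, with $\cK^\vee$ chosen according to the same rule as before. Let $\mathsf M$ express them in the normalized basis. Then $Y(x,y)-Y(x,y_0)=\Lambda\Xi(x)$ with $\Lambda$ linear, and Proposition~\ref{prop:finite} gives $\|\Lambda\|\leq CN/t$.

We have $\|\mathsf M\|\leq C\|\Lambda\|$. If $\cF\not\cong\cF^\vee$, this is clear, since $\Lambda$ restricts to $\mathsf M\otimes\pi_1$. Otherwise $\mathsf M\mapsto\Lambda$ is a fixed linear map, and it suffices to check injectivity. If $\mathsf M\neq0$, there is $m\neq0$ such that the range of $\Lambda$ contains $\phi m\T-\epsilon m\phi\T$ for all $\phi\in E_1^*$. These all vanish only if $\dim E_1=1$ and $\epsilon=1$, which would give $\cS=0$. We conclude that, for all but $o(N)$ vertices $y$,
\begin{equation}\label{eq:diff}
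 \|L^{-1}(\xi\delta_y-\xi\delta_{y_0})\|_\infty\leq CN^{2\kappa+2}|\xi|\,,\qquad\xi\in E_1\,.
\end{equation}

\smallskip\noindent\emph{Step 3: an arbitrary row.}
Let $e$ be any edge, let $\phi$ be a unit vector in its dual edge space, and put $u=(L^\vee)^{-1}(\phi\delta_e)$. For $(y,1)\neq e$, identity \eqref{eq:recip} gives $\pi_1u(y)=-G(e,y)\T\phi$. By \eqref{eq:diff},
\[
 |\pi_1u(y)+G(e,y_0)\T\phi|\leq CN^{2\kappa+2}
\]
for all but $o(N)$ vertices $y$. If $\|u\|_\infty\geq C_*$, the second alternative in \eqref{eq:alt} holds. Proposition~\ref{prop:finite}, with $\cK=0$ and $\cK^\vee=\C u$, then gives $\|u\|_\beta\leq CN^{2\kappa+3}$. In either case $\|u\|_\infty\leq CN^{3\kappa+3}$.

This bounds all entries of $(L^\vee)^{-1}$. By Lemma~\ref{lem:dual}, $\|L^{-1}\|\leq CN^{3\kappa+4}$, and we may take $K=3\kappa+5$.
\end{proof}

\subsection{Polynomials and digraphs}
\begin{proof}[Proof of Theorem~\ref{thm:small}]
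Let $z\notin\mathcal N_p$. A Jordan--H\"older filtration of $\cF_z$ makes every $L(\mathbf U)$ block triangular, with square diagonal blocks belonging to stable sheaves. By Lemma~\ref{lem:lin}, these sheaves are nonresonant. If $L_j$ denotes their operators, then $\|L^{-1}\|\leq C\prod_j(1+\|L_j^{-1}\|)$.

Lemma~\ref{lem:thin} bounds the factors that are not branching. Theorem~\ref{thm:sheaf} bounds the others, after relabelling the generators so that $E_1\neq0$. Lemma~\ref{lem:lin} completes the proof.
\end{proof}

We recall two facts from \cite[Lemmas~2.2 and~6.2]{HH}. If $d\geq3$, events of probability $o(1)$ for $P_1+\dots+P_d$ have probability $o(1)$ for $A$. If $d=2$, then $A$ has the law of $P_1^{-1}(I+P_2)$, with $\sigma_2$ an Ewens permutation, conditioned on an event whose probability is bounded away from zero. We work in these permutation models for the rest of the paper.

\begin{proof}[Proof of Theorem~\ref{thm:digraph}]
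The singular values of $A-w$ are those of $a_0+\sum_ia_iP_i$, where
\[
 (a_0,\dots,a_d)=(-w,1,\dots,1)\quad(d\geq3)\,,\qquad(a_0,a_1,a_2)=(1,-w,1)\quad(d=2)\,.
\]
Thus $a_1,\dots,a_d$ and $a_0+\dots+a_d$ are nonzero, and $a_0\neq0$ if $d=2$. With $B=\{o,g_1,\dots,g_d\}$, the sheaf \eqref{eq:lin} has $E_i=\C$ and
\[
 V=\Bigl\{(v_0,\dots,v_d):\sum_{j=0}^da_jv_j=0\Bigr\}\,,\qquad\pi_iv=v_i\,,\quad\pi_{-i}v=v_0\,.
\]
It has no nonzero constant section. A subsheaf using exactly $m$ edge spaces, $0<m<d$, has $v_0=0$ and vertex dimension at most $m-1$. So the sheaf is stable.

A vector with $v_0\neq0$ has at least three nonzero half-edges. A nonzero vector with $v_0=0$ has at least two, all with $h>0$. This proves (B1), and (B2) with $R=2$. The dual consists of the $(u_h)$ with $u_i=ca_i$ and $\sum_iu_{-i}=-ca_0$ for some $c$. The same argument applies to it with the signs exchanged, so the sheaf is branching.

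The vectors vanishing on all negative half-edges form a space of dimension $d-1$ in $V$. In $V^\vee$ this dimension is zero if $a_0\neq0$, and one if $a_0=0$, in which case $d\geq3$. So the sheaf is not self-dual.

Choose transcendental numbers $w_N'$ with $|w_N'-w_N|\leq e^{-N}$. They are not eigenvalues of any integer matrix, so the corresponding operators $L$ are always invertible. Their sheaves converge to the one above, after identifying vertex spaces by orthogonal projection. Theorem~\ref{thm:sheaf} and Lemma~\ref{lem:lin} give the bound at $w_N'$. It passes to $w_N$ after increasing $K$.
\end{proof}

\section{Hermitization and the Brown measure}\label{sec:girko}

\subsection{Regularized determinants}
Let $s_j$ be the singular values of $p_N-z$, and put
\[
 \Psi_N(z,\eta)=\frac1{2kN}\sum_j\log(s_j^2+\eta^2)\,,\qquad\Psi(z,\eta)=\frac12\int\log(s^2+\eta^2)\dd\nu_z(s)\,.
\]
The logarithmic potential of $\mu_{p_N}$ is $U_N(z)=\Psi_N(z,0)$, and $\Psi(z,\eta)$ decreases to $U_p(z)$ as $\eta\downarrow0$.

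We use the quantitative weak convergence theorem of Chen, Garza-Vargas, Tropp and van Handel \cite[Theorem~6.1 and Corollary~7.2]{CGVTH}; see also the proof of \cite[Proposition~6.3]{HH}. If $q=\sum_gq_g\otimes g$ is self-adjoint with $\sum_g\|q_g\|\leq\Lambda$, and $\psi$ is smooth, then the expected normalized trace of $\psi(q_N)$ differs from the normalized trace of $\psi(q)$ by at most $C\|\psi\|_{C^5[-\Lambda,\Lambda]}/N$. Here $C$ depends only on $d$, $\Lambda$ and the degree of $q$. The constant vectors, which are removed in \cite{CGVTH}, contribute at most $\|\psi\|_\infty/N$.

Apply this to the Hermitization of $p-z$, with $\psi(s)=\frac12\log(s^2+\eta^2)$. For $N^{-1/6}\leq\eta\leq1$, the error is $O(N^{-1}\eta^{-5})$. A transposition is a perturbation of bounded rank, so it changes $\Psi_N$ by $O(N^{-1}\log N)$. The exposure martingale then gives variance $O(N^{-1}\log^2N)$. Hence, locally uniformly in $z$,
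\begin{equation}\label{eq:weak}
 \E|\Psi_N(z,\eta)-\Psi(z,\eta)|\leq CN^{-1/6}\,,\qquad N^{-1/6}\leq\eta\leq1\,.
\end{equation}
This also holds in the model for $d=2$, with $p=g_1+g_2$. Indeed, replacing the Ewens permutation by a uniform one costs $O(N^{-1}\log^2N)$ in expectation, and then $P_1^{-1}$ and $P_1^{-1}P_2$ are independent and uniform.

\begin{lemma}\label{lem:untruncate}
Let $\eta=N^{-1/6}$ and $2\eta\leq\eta'\leq1$. If $\smin(p_N-z)\geq N^{-K}$, then
\[
 0\leq\Psi_N(z,\eta)-U_N(z)\leq\frac{C_K\log N}{\log(\eta'/\eta)}\bigl(\Psi_N(z,\eta')-\Psi_N(z,\eta)\bigr)\,.
\]
\end{lemma}

\begin{proof}
Put $Q(s)=(s^2+\eta'^2)/(s^2+\eta^2)$. For $N^{-K}\leq s\leq\eta$, we have $\log(1+\eta^2/s^2)\leq C_K\log N$ and $Q(s)\geq\eta'/\eta$. For $s\geq\eta$, we have $1+\eta^2/s^2\leq Q(s)$. Sum over the singular values.
\end{proof}

\subsection{The global and local laws}
\begin{proof}[Proof of Theorem~\ref{thm:brown}]
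For almost every $z$, the value $U_p(z)$ is finite and Theorem~\ref{thm:small} applies. Take $\eta=N^{-1/6}$ and $\eta'=N^{-1/12}$. By \eqref{eq:weak}, both $\Psi_N(z,\eta)$ and $\Psi_N(z,\eta')$ tend to $U_p(z)$ in probability. Lemma~\ref{lem:untruncate} gives $U_N(z)\to U_p(z)$ in probability.

The functions $U_N$ and $U_p$ are potentials of probability measures on a fixed disk, so they are uniformly bounded in $L^2_{\rm loc}$. It follows that $\E\int_{\mathbb D}|U_N-U_p|\to0$ for every compact $\mathbb D$. For $f\in C_c^2(\C)$,
\[
 \int f\dd(\mu_{p_N}-\mu_p)=\frac1{2\pi}\int\Delta f\,(U_N-U_p)\dd^2z\longrightarrow0
\]
in probability, which proves the theorem.
\end{proof}

With Theorem~\ref{thm:digraph} as input, the same proof recovers $\mu_A\to\mu_d$ for every $d\geq2$.

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Here $p=g_1+\dots+g_d$. By \cite[Section~6.1]{HH}, which uses \cite[Lemma~A.1]{AD} for $d\geq3$, we have $\nu_z([0,s])\leq Cs$ locally uniformly in $z$. Thus $0\leq\Psi(z,\eta)-U_p(z)\leq C\eta$. Put $r=N^{-a}$ and
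\[
 \varphi_N(\zeta)=r^{-2}(U_N-U_p)(w+r\zeta)\,.
\]
The quantity in the theorem equals $(2\pi)^{-1}\int\Delta f\,\varphi_N$. It suffices to show that $\varphi_N\to0$ in $L^1_{\rm loc}$, in probability.

For fixed $\zeta$, apply Theorem~\ref{thm:digraph} with $w_N=w+r\zeta$, and then Lemma~\ref{lem:untruncate} with $\eta'=2\eta$. Together with \eqref{eq:weak}, this gives
\[
 \varphi_N(\zeta)=O_{\Pp}(N^{2a-1/6}\log N)=o_{\Pp}(1)\,.
\]
Since $U_N\leq\Psi_N(\cdot,\eta)$, estimate \eqref{eq:weak} also gives $\E\int_{\mathbb D}\max(\varphi_N,0)\to0$ for compact $\mathbb D$.

The density of $\mu_d$ is bounded, so $\Delta\varphi_N\geq-C$. The mean of $\varphi_N$ over the disk of radius $\eps$ around $\zeta$ is therefore at least $\varphi_N(\zeta)-C\eps^2$. Hence the integral of $|\varphi_N|$ over that disk is at most $C\eps^4+o_{\Pp}(1)$. Covering $\mathbb D$ by $O(\eps^{-2})$ fixed disks gives
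\[
 \int_{\mathbb D}|\varphi_N|\leq C\eps^2+o_{\Pp}(1)\,.
\]
Letting $\eps\downarrow0$ proves the theorem in the permutation models, and hence for $A$.
\end{proof}

\end{document}
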